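\documentclass[12pt]{amsart}
\usepackage{amssymb,bm,upgreek,enumitem,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\roman*),font=\upshape,leftmargin=3.5em}

\DeclareMathOperator{\ac}{ac}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\langle P\rangle}
\newcommand{\der}{\partial}
\newcommand{\x}{\times}
\newcommand{\prece}{\preccurlyeq}
\newcommand{\succe}{\succcurlyeq}
\newcommand{\nas}{\not\asymp}
\newcommand{\les}{\leqslant}
\newcommand{\ges}{\geqslant}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\deft}[1]{\textbf{\textup{#1}}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
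\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\title{Model theory of transseries with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Logarithmic-exponential transseries can be formed over any field of characteristic zero whose additive group is ordered. We prove an Ax--Kochen/Ershov theorem for the resulting differential fields, with relative model completeness, a relative quantifier elimination, and transfer of decidability and NIP. In particular, the differential field of complex transseries with its leading coefficient map is model complete and decidable. The results on completeness and stable embeddedness extend to tame pairs.

Every differential-valued field of $H$-type embeds into a model of our axioms. We deduce that it is decidable whether a system of algebraic differential equations and asymptotic inequalities can be solved in some such field, although this class of fields has no model companion.
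\end{abstract}
\maketitle

\section{Introduction}

The differential field $\T$ of logarithmic-exponential transseries has its origins in work of Dahn and G\"oring \cite{DG} and \'Ecalle \cite{Ec}; see \cite{DMM} for its construction. Aschenbrenner, van den Dries, and van der Hoeven \cite{ADH} axiomatized its theory as an ordered valued differential field and showed that it is model complete and decidable and has NIP. This makes $\T$ a universal domain for asymptotic differential algebra, as long as the fields concerned are ordered.

The ordering is a serious restriction. Even in the algebraic closure $\T[\ii]$, the equation $y'=\ii y$ has no nonzero solution. Yet Rosenlicht's differential-valued fields \cite{Ro} involve no ordering, and most of the algebra in \cite{ADH} is developed for all differential-valued fields of $H$-type. Van der Hoeven \cite{vdH} constructed fields of \emph{complex transseries}, which contain $e^{\ii x}$ and in which every nonconstant differential polynomial has a zero, and he gave an algorithm for solving a single equation in one unknown in them. The introduction of \cite{ADH} names the model theory of such fields as a challenge for the future. That challenge is the subject of this paper.

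To build transseries over a field $k$, one must decide for each infinite series $f$ whether $e^f$ is infinite or infinitesimal. Fix an ordering of the \emph{additive} group of $k$ in which $1$ is positive, let $P$ be its set of positive elements, and declare $e^f$ infinite when the leading coefficient of $f$ is in $P$. With $\bm k=(k,P)$, this gives a valued differential field $\T_{\bm k}$ with constant field $k$ and a leading coefficient map $\ac\colon\T_{\bm k}\to k$. The ordered field $\R$ gives $\T$. We write $\T_{\CC}$ for the field given by $k=\CC$ and
\[
P\ =\ \{c:\operatorname{Re}c>0\}\cup\ii\R^{>}.
\]
This is the well-based version of van der Hoeven's field, with the same half-plane chosen at every monomial. His construction also allows the half-plane to vary with the monomial, and we do not determine the complete theories of all those variants.

\begin{thm}[Theorem~\ref{thm:complex}]
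The differential field $\T_{\CC}$ with its leading coefficient map is model complete, decidable, and has NIP. The subsets of $\CC^n=\R^{2n}$ definable in it are exactly the semialgebraic ones.
\end{thm}

This is a case of our main result. Ax--Kochen \cite{AK} and Ershov \cite{Er} showed that in characteristic zero the theory of the Laurent series field $k(\!(t)\!)$ depends only on the theory of $k$. The same principle holds for transseries with their derivation.

\begin{thm}[Section~\ref{sec:AKE}]\label{thmint:AKE}
Let $\bm k=(k,P)$ and $\bm k^*=(k^*,P^*)$ be as above. Construe $\T_{\bm k}$ and $\T_{\bm k^*}$ as differential fields, with or without the valuation and the leading coefficient map. Then:
\begin{enumerate}
\item $\T_{\bm k}\equiv\T_{\bm k^*}$ if and only if $\bm k\equiv\bm k^*$;
\item if $\bm k\prece\bm k^*$, then $\T_{\bm k}\prece\T_{\bm k^*}$;
\item a subset of $k^n$ is definable in $\T_{\bm k}$ if and only if it is definable in $\bm k$;
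\item $\T_{\bm k}$ is decidable if and only if $\bm k$ is, and has NIP if and only if $\bm k$ does.
\end{enumerate}
\end{thm}

The axioms behind this theorem define what we call \emph{closed oriented fields}. Quantifiers can be eliminated down to the constants with the help of one very slowly growing parameter. Below, $\ell_n$ is the $n$th iterated logarithm of $x$.

\begin{thm}[Theorem~\ref{thm:QE}]
For every formula $\varphi(u)$ there is a formula $\theta(u,z)$ in the language with $\ac$ and $P$, all of whose quantifiers range over constants, such that for all $\bm k$ as above and all tuples $a$ in $\T_{\bm k}$,
\[
\T_{\bm k}\models\varphi(a)\leftrightarrow\theta(a,\ell_n)\qquad\text{for all sufficiently large }n.
\]
\end{thm}

These structures depend on the choice of $P$. Taken together, however, they serve as universal domains for unordered asymptotic differential algebra, and this has consequences in which no choices appear.

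\begin{thm}[Section~\ref{sec:universal}]
Every differential-valued field of $H$-type embeds into a closed oriented field. There is an algorithm that decides whether a given finite system of algebraic differential equations, inequations, and asymptotic inequalities over $\Q$, in any number of unknowns, has a solution in some differential-valued field of $H$-type. The theory of these fields has no model companion.
\end{thm}

The closest earlier results concern real closed fields. Besides \cite[Chapter~16]{ADH}, they include Kaplan's model completeness theorem for $\T$ with exponentiation \cite{Ka} and the Ax--Kochen/Ershov theorems of Pynn-Coates \cite{PCpre,PCtame}. The latter are about coarsenings of the natural valuation, and \cite{PCtame} uses them to determine the theory of tame pairs of models of the theory of $\T$. In Section~\ref{sec:pairs} we obtain the corresponding completeness, model completeness, and stable embeddedness theorems for arbitrary coefficients.

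We use the results of \cite[Chapters~11--15]{ADH} as black boxes, and our embedding theorem in Section~\ref{sec:embed} follows the plan of \cite[Sections~16.1, 16.2]{ADH}. There, the essential types are determined by cuts in the ordering, and so are obviously finitely satisfiable. Here a type records infinitely many leading coefficients, which interact with the valuation, and finite satisfiability is the main point. We prove it in Lemma~\ref{lem:kappa} and Proposition~\ref{prop:copy}. It rests on the elementary fact that either $P$ is a field ordering or every nonzero constant is a product of three elements of $P$.

\section{Preliminaries and notation}\label{sec:prelim}

All fields have characteristic $0$, and ``definable'' allows parameters.

\subsection{Differential-valued fields}
Let $K$ be a valued differential field, with derivation $\der$, constant field $C$, valuation $v\colon K^\x\to\Gamma$, valuation ring $\OO$, and maximal ideal $\oo$. For other fields we add a subscript or a star. We write $f\prece g$, $f\prec g$, $f\asymp g$, $f\sim g$ for $vf\ges vg$, $vf>vg$, $vf=vg$, $f-g\prec g$, respectively. The notation $g\nas1$ includes that $g\neq0$, and $f\prec A$ means that $f\prec a$ for all $a\in A$. Put $g^\dagger\coloneqq g'/g$, $K^\dagger\coloneqq\{g^\dagger:g\in K^\x\}$, and $K^{\succ1}\coloneqq K\setminus\OO$.

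We say that $K$ is a \deft{differential-valued field of $H$-type} if:
\begin{enumerate}[label=(D\arabic*)]
\item $\OO=C+\oo$;
\item $f'\prec g^\dagger$ whenever $f\prece1$ and $g\nas1$;
\item $f^\dagger\succe g^\dagger$ whenever $f\succe g\succ1$.
\end{enumerate}
From now on we abbreviate this to \deft{d-valued field}, so $H$-type is always included. The class is closed under multiplying the derivation by a nonzero element. Let $K$ be d-valued. By \cite[Sections~9.1, 10.1]{ADH}, we have $f'\prec g'$ whenever $f\prec g\nas1$, and
\begin{equation}\label{eq:der}
f\prece g\Leftrightarrow f'\prece g',\qquad f\sim g\Leftrightarrow f'\sim g'\qquad(f,g\nas1).
\end{equation}
For $g\nas1$ and $h\neq0$, (D2) and (D3) give
\begin{equation}\label{eq:dag}
h\asymp g\Rightarrow h^\dagger\sim g^\dagger,\quad
h^\dagger\prec g^\dagger\Rightarrow|vh|<|vg|,\quad
h^\dagger\sim g^\dagger\Rightarrow|vh-vg|<|vg|.
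\end{equation}
In the last case, $vh$ is nonzero and has the sign of $vg$.

\begin{lem}\label{lem:slow}
Let $e\nas1$, $\phi\coloneqq e^\dagger$, and $f,s\in K^\x$.
\begin{enumerate}
\item If $f^\dagger\succ\phi$, then $(f^\dagger/\phi)^\dagger\prec f^\dagger$ and $(f'/\phi)^\dagger\sim f^\dagger$.
\item If $w\coloneqq(s/\phi)^\dagger\succ\phi$, then $(s/w)'\sim s$.
\end{enumerate}
\end{lem}
\begin{proof}
In (i), $u\coloneqq\phi/f^\dagger\prec1$, so $u'\prec\phi$ by (D2). Hence $u^\dagger\prec f^\dagger$, and it remains to note that $f'/\phi=f/u$. For (ii), apply (i) to $s/\phi$ to get $(s/w)^\dagger=w-(w/\phi)^\dagger\sim w$.
\end{proof}

\subsection{Newtonianity and $\upomega$-freeness}
Put $\Psi\coloneqq\{v(g^\dagger):g\nas1\}$. Then $K$ is \deft{grounded} if $\Psi$ has a maximum, and \deft{ungrounded} if $\Psi$ is nonempty without a maximum. Suppose that $K$ is ungrounded. It is \deft{$\upomega$-free} if for each $f\in K$ some $g\succ1$ satisfies $f-2(g^{\dagger\dagger})'+(g^{\dagger\dagger})^2\succe(g^\dagger)^2$.

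Let $Q\neq0$ be a differential polynomial over $K$ in one indeterminate, and let $\phi\in K$ satisfy $\phi\succe g^\dagger$ for some $g\nas1$. Rewrite $Q$ in terms of $\phi^{-1}\der$, divide by a coefficient of least valuation, and reduce modulo $\oo$. The degree of the result is the same for all such $\phi$ of large enough valuation, and is the Newton degree of $Q$. We call $K$ \deft{newtonian} if each $Q$ of Newton degree $1$ has a zero in $\OO$. Both $\upomega$-freeness and newtonianity are recursively axiomatizable, and by their definitions they pass to unions of chains.

Here are the results that we quote. None of them assumes an ordering.

\begin{fact}\label{fact:omega}
Let $K$ be d-valued.
\begin{enumerate}
\item If $K$ is $\upomega$-free, then for each $s\in K^\x$ there is $f\nas1$ in $K$ with $f'\sim s$, and every differentially algebraic d-valued extension of $K$ is $\upomega$-free \cite[11.6.8, 11.7.3, 13.6.1]{ADH}.
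\item If $K$ is ungrounded and a union of grounded d-valued subfields, then $K$ is $\upomega$-free \cite[11.7.15]{ADH}.
\item If $K$ is $\upomega$-free, so is each d-valued subfield $E$ with $\Gamma_E^<$ cofinal in $\Gamma^<$ \cite[Section~11.7]{ADH}.
\item $K$ has an $\upomega$-free d-valued extension \cite[11.7.18]{ADH}.
\item The algebraic closure of $K$ is d-valued. For each field $k\supseteq C$ there is a d-valued extension $K(k)$ with constant field $k$ and value group $\Gamma$ \cite[10.1.23, 10.5.15]{ADH}.
\end{enumerate}
\end{fact}

\begin{fact}\label{fact:newt}
Let $K$ be an $\upomega$-free d-valued field.
\begin{enumerate}
\item $K$ has a \deft{newtonization}: an immediate differentially algebraic newtonian d-valued extension that embeds over $K$ into every newtonian d-valued extension \cite[14.5.4]{ADH}, \cite{PCnewt}.
\item If $K$ is newtonian, then it is henselian, $\der K=K$, and $\der\OO\subseteq(1+\oo)^\dagger$ \cite[Section~14.2]{ADH}.
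\item Let $K$ be newtonian and let $f,f^*$ lie in ungrounded d-valued extensions of $K$. Suppose that $v(f-K)$ has no maximum and $v(f-a)=v(f^*-a)$ for all $a\in K$. Then $K\langle f\rangle$ is an immediate extension of $K$, and $f\mapsto f^*$ gives an isomorphism $K\langle f\rangle\to K\langle f^*\rangle$ of valued differential fields over $K$ \cite[11.4.7, 11.4.8, 14.0.2]{ADH}, \cite{PCnewt}.
\item If $\der K=K$ and $K$ is a directed union of spherically complete grounded d-valued subfields, then $K$ is newtonian \cite[15.0.1]{ADH}.
\end{enumerate}
\end{fact}

We call a d-valued field $K$ \deft{closed} if it is $\upomega$-free and newtonian and $K^\dagger=K$. Then $K^\x/C^\x\cong(K,+)$, so $\Gamma$ is divisible, and each $s\in K^\x$ is the derivative of some $f\nas1$.

\section{Oriented fields and transseries}\label{sec:oriented}

\subsection{Cones and orientations}
A \deft{cone} of a field $k$ is the set $P$ of positive elements for a total ordering of the group $(k,+)$ with $1>0$. Put $\PP\coloneqq\{p_1p_2p_3:p_1,p_2,p_3\in P\}$.

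\begin{lem}\label{lem:cone}
If $P$ is a cone of $k$, then $\PP$ is a subgroup of $k^\x$, equal to $P$ or to $k^\x$. Every additive subsemigroup of $k$ containing $1$ but not $0$ is contained in a cone.
\end{lem}
\begin{proof}
If $P$ is closed under multiplication, then it is a field ordering and $\PP=P$ is a group. Otherwise take $a,b\in P$ with $d\coloneqq-ab\in P$. Both $d=d\cdot1$ and $-d$ are products of two elements of $P$. For $c\in k^\x$, one of $c/d$ and $c/(-d)$ lies in $P$, so $c\in\PP$.

Let $S$ be a maximal semigroup containing the given one but not $0$. If $c\neq0$ and $\pm c\notin S$, then by maximality $-mc,nc\in S$ for some $m,n\ges1$, so $0\in S$. Hence $S$ is a cone.
\end{proof}

As in \cite{Pas}, but with values in the constants, an \deft{angular component} on a d-valued field $K$ is a homomorphism $\ac\colon K^\x\to C^\x$ with $\ac(f)=c$ whenever $f\sim c\in C^\x$. We set $\ac(0)\coloneqq0$.

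\begin{defn}
An \deft{oriented field} is a d-valued field $K$ with a cone $P$ of $C$ and an angular component such that for all $f\in K$ and $g\succ1$:
\begin{enumerate}[label=(O\arabic*)]
\item if $f'\sim g^\dagger$, then $\ac(f)\in P$;
\item $\ac(g^\dagger)\in\PP$.
\end{enumerate}
\end{defn}

In (O1) we necessarily have $f\succ1$, by (D2). Axiom (O2) is vacuous unless $P$ is a field ordering. A \deft{substructure} of an oriented field is a differential subfield closed under $\ac$; it is again an oriented field. An \deft{embedding} of oriented fields is one of valued differential fields that also respects $P$ and $\ac$.

\begin{lem}\label{lem:sign}
Let $K$ be oriented and $g\in K^\x$.
\begin{enumerate}
\item If $f\succ1$ and $f'\sim g^\dagger$, then $g\nas1$, and $g\succ1\Leftrightarrow\ac(f)\in P$.
\item Let $e\nas1$ and $\phi\coloneqq e^\dagger$. If $g^\dagger\succ\phi$ and $w\coloneqq(g^\dagger/\phi)^\dagger\succ\phi$, then $g\nas1$, and $g\succ1\Leftrightarrow\ac(g^\dagger/w)\in P$.
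\end{enumerate}
\end{lem}
\begin{proof}
If $g\asymp1$, then $g^\dagger\asymp g'$, which is $\prec f'$ in (i) and $\prec\phi$ in (ii). So $g\nas1$. Now apply (O1) to $g$ or $1/g$, using Lemma~\ref{lem:slow}(ii) for (ii).
\end{proof}

\subsection{Leading coefficients of logarithmic derivatives}
Let $K$ be a closed oriented field. For $\beta=vg<0$, take $f$ with $f'=g^\dagger$ and put
\[
\kappa(\beta)\coloneqq\ac(g^\dagger)\in\PP,\qquad\chi(\beta)\coloneqq vf\in\Gamma^<,\qquad\pi(\beta)\coloneqq\ac(f)\in P.
\]
These depend only on $\beta$, by \eqref{eq:der} and \eqref{eq:dag}. From $g^\dagger=ff^\dagger$ we get
\begin{equation}\label{eq:kappa}
\kappa(\beta)=\pi(\beta)\,\kappa(\chi\beta).
\end{equation}
The map $\chi$ is weakly increasing by (D3), and $\beta<\chi\beta$ since $f'\prec g'$. The map $(\chi,\pi)\colon\Gamma^<\to\Gamma^<\x P$ is surjective, by $K^\dagger=K$ and Lemma~\ref{lem:sign}(i). Its fibre through $\beta$ is $\beta+\{vu:u^\dagger\prec g^\dagger\}$, a coset of a convex subgroup, and $\kappa$ is constant on it. We set $\chi(-\infty)\coloneqq-\infty$ and $\chi(0)\coloneqq0$.

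\begin{lem}\label{lem:kappa}
Let $J=(\alpha_1,\alpha_2)$ be an open interval of $\Gamma$, with $-\infty\les\alpha_1<\alpha_2\les0$.
\begin{enumerate}
\item If $\chi^3\alpha_1<\chi^3\alpha_2$, for instance if $\alpha_2=0$, then $\kappa(J)=\PP$.
\item If $E\supseteq C$ is a closed substructure of $K$ and $\alpha_1,\alpha_2\in\Gamma_E\cup\{-\infty\}$, then $\kappa(J\cap\Gamma_E)=\kappa(J)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), let $d\in\PP$ and take $\gamma$ strictly between $\chi^3\alpha_1$ and $\chi^3\alpha_2$. By Lemma~\ref{lem:cone}, $d/\kappa(\gamma)$ is a product of three elements of $P$. Three applications of surjectivity and \eqref{eq:kappa} give $\beta$ with $\chi^3\beta=\gamma$ and $\kappa(\beta)=d$. By monotonicity, $\beta\in J$.

For (ii), let $\beta\in J$. If $\chi^3\alpha_1<\chi^3\alpha_2$, then we apply (i) in $E$. Otherwise $\chi^3\beta=\chi^3\alpha_1\in\Gamma_E$. So it suffices to show by induction on $r\ges1$, for all $J$ at once, that $\kappa(\beta)\in\kappa(J\cap\Gamma_E)$ whenever $\beta\in J$ and $\chi^r\beta\in\Gamma_E$.

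Suppose that $\chi\beta\in\Gamma_E$. By surjectivity in $E$, the fibre $B$ of $(\chi,\pi)$ through $\beta$ contains some $\beta_0\in\Gamma_E$. If $\beta_0\in J$, we are done. If not, the convex set $B$ contains an endpoint $\alpha\in\Gamma_E^<$ of $J$. Since $E$ is ungrounded, $B$ contains $\alpha\pm\varepsilon$ for all small enough $\varepsilon\in\Gamma_E^>$, so it meets $J\cap\Gamma_E$.

Suppose that $\chi\beta\notin\Gamma_E$. Then $\chi\alpha_1<\chi\beta<\chi\alpha_2$, and induction gives $\gamma\in\Gamma_E$ between these bounds with $\kappa(\gamma)=\kappa(\chi\beta)$. Take $\beta_0\in\Gamma_E^<$ with $\chi\beta_0=\gamma$ and $\pi(\beta_0)=\pi(\beta)$. Then $\beta_0\in J$ and $\kappa(\beta_0)=\kappa(\beta)$.
\end{proof}

A \deft{logarithmic sequence} is a sequence $(y_n)_{n\in\N}$ with $y_n\succ1$ and $y_{n+1}'=y_n^\dagger$. Each $y_0\succ1$ in $K$ begins one, and it determines each $y_n$ up to $\sim$. Note that $y_{n+1}^\dagger=y_n^\dagger/y_{n+1}\prec y_n^\dagger$ and $\ac(y_{n+1})\in P$.

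\begin{cor}\label{cor:logseq}
Let $b\succ1$, $c_0\in C^\x$, $c_1,\dots,c_N\in P$, and $d\in\PP$. Then $K$ has a logarithmic sequence $(y_n)$ with $y_0\prec b$, $\ac(y_0^\dagger)=d$, and $\ac(y_n)=c_n$ for $n\les N$.
\end{cor}
\begin{proof}
Lemma~\ref{lem:kappa}(i) gives $y_N$ with $\chi^N(vb)<vy_N<0$, $\ac(y_N)=c_N$, and $\ac(y_N^\dagger)=d/(c_1\cdots c_N)$. For $n<N$ define $y_n$ by $y_n^\dagger=y_{n+1}'$ and $\ac(y_n)=c_n$. Then $y_n\succ1$ by Lemma~\ref{lem:sign}(i), and the rest follows from \eqref{eq:kappa} and the monotonicity of $\chi$.
\end{proof}

The field $K$ has \deft{small derivation}, meaning $\der\oo\subseteq\oo$, exactly when $\ell_0'=1$ for some $\ell_0\succ1$. In that case let $(\ell_n)$ be a logarithmic sequence beginning with $\ell_0$. The constants $t_n\coloneqq\ac(\ell_n)$ do not depend on these choices, and
\begin{equation}\label{eq:t}
t_0\in\PP,\qquad t_n\in P\quad(n\ges1).
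\end{equation}
A \deft{coefficient structure} is a field with a cone and constants $t_n$ satisfying \eqref{eq:t}. That of $K$ is $\bm C\coloneqq(C,P,(t_n))$. We regard a pair $(k,P)$ as a coefficient structure with all $t_n=1$. Other values of $t_n$ are needed in Section~\ref{sec:universal}.

\subsection{The construction of $\T_{\bm k}$}
Fix a coefficient structure $\bm k=(k,P,(t_n))$. We adapt the construction of $\T$ in \cite{DMM}. For an ordered abelian group $A$, let $k[[e^A]]$ be the Hahn field on a multiplicative copy of $A$, with $e^a\succ1$ if and only if $a>0$, and let $\ac$ take leading coefficients. For a Hahn field $F$, let $F^\uparrow$ be the group of series all of whose monomials are $\succ1$.

Let $z$ be a symbol. Put $A_{-1}\coloneqq\{0\}$, $\E_{-1}\coloneqq k$, and for $n\ges0$,
\[
A_n\coloneqq\E_{n-1}^\uparrow\oplus kz,\qquad\E_n\coloneqq k[[e^{A_n}]],
\]
where $f+cz>0$ means that $\ac(f)\in P$, or $f=0$ and $c\in P$. By induction, $A_{n-1}$ is a convex subgroup of $A_n$. It has a complement $B_n$: take $B_0\coloneqq kz$, and for $n\ges1$ take the series in $\E_{n-1}$ with all monomials $\succ\E_{n-2}$. Thus $\E_n=\E_{n-1}[[e^{B_n}]]$. Starting with $\delta=0$ on $k$, we define $\delta\colon A_n\to\E_{n-1}$ and $\delta\colon\E_n\to\E_n$ recursively by
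\[
\delta(f+cz)\coloneqq\delta f+c,\qquad\delta\sum_{b\in B_n}f_be^b\coloneqq\sum_{b\in B_n}(\delta f_b+f_b\,\delta b)e^b.
\]
This is a derivation of $\E\coloneqq\bigcup_n\E_n$ that commutes with infinite sums in each $\E_n$, and $\delta e^a=e^a\delta a$.

\begin{lem}\label{lem:E}
For each $n\ges0$:
\begin{enumerate}
\item if $0<a\les b$ in $A_n$, then $1\prece\delta a\prece\delta b$ and $\ac(\delta a)\in\PP$;
\item in $\E_n$ we have $\delta f\prec1$ if $f\prece1$, and $\delta g/g\sim\delta a$ if $g\asymp e^a$, $a\neq0$;
\item $\E_n=\delta\E_n+k$.
\end{enumerate}
Hence $(\E_n,\delta)$ is d-valued with constant field $k$ and $\max\Psi=0$.
\end{lem}
\begin{proof}
We use induction on $n$. Let $a=f+cz>0$. If $f=0$, then $\delta a=c\in P$. Otherwise $f\asymp e^{a_1}$ with $0<a_1\in A_{n-1}$, and $\delta a\sim f\,\delta a_1\succ1$. This gives (i).

For $a<0$ we have $e^a\delta a\prec1$: by induction if $a\in A_{n-1}$, and because $e^a\prec\E_{n-1}^\x$ otherwise. Summing gives the first half of (ii). For the second half, write $g=ce^a(1+\varepsilon)$ with $\varepsilon\prec1$.

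For (iii), let $0\neq b\in B_n$ and $f\in\E_{n-1}$. By the computation for (i), $\delta b\succ\delta a$ for all $a\in A_{n-1}$. So (ii) gives $\delta g\prec g\,\delta b$ for all $g\in\E_{n-1}^\x$. Thus $g\mapsto(f-\delta g)/\delta b$ is a strict contraction of the spherically complete field $\E_{n-1}$, and it has a fixed point $g$ \cite[Section~2.2]{ADH}. Then $\delta(ge^b)=fe^b$. Sum over $b$, using induction for $b=0$.
\end{proof}

For $c\in P$, substituting $e^{cz}$ for $z$ defines an embedding $\sigma_c\colon\E\to\E$. In detail, the maps $\sigma_c\colon A_n\to A_{n+1}$ and $\sigma_c\colon\E_n\to\E_{n+1}$ are given recursively by
\[
\sigma_c(f+dz)\coloneqq\sigma_cf+de^{cz},\qquad\sigma_c\sum d_ae^a\coloneqq\sum d_ae^{\sigma_ca}.
\]
By induction, $\sigma_c$ sends positive elements of $A_n$ above $kz$, and so sends infinite monomials to monomials $\succ e^{cz}$. Hence it preserves the orderings of the $A_n$, the valuation, and $\ac$. Another induction gives $\delta\sigma_c=ce^{cz}\sigma_c\delta$. We let $\T_{\bm k}$ be the direct limit of
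\[
\E\xrightarrow{\ \sigma_{t_1}\ }\E\xrightarrow{\ \sigma_{t_2}\ }\E\longrightarrow\cdots.
\]
For $m\ges0$, write $\E(m)=\bigcup_n\E_n(m)$ for the $m$th copy of $\E$, and let $z_m$ be the element $e^{t_{m+1}z}$ of $\E(m+1)$. We identify $f+cz$ in the $m$th copy of $A_n$ with $f+cz_m\in\T_{\bm k}$; it is positive exactly when its leading coefficient is in $P$. On $\E(m)$ put
\[
\der\coloneqq\phi_m\delta,\qquad\phi_m\coloneqq(t_0\cdots t_m\,z_0\cdots z_{m-1})^{-1}.
\]
These derivations are compatible, by the formula for $\delta\sigma_c$. They satisfy $z_m'=\phi_m$ and $(e^a)^\dagger=a'$. If $\bm k\subseteq\bm k^*$, then $\T_{\bm k}\subseteq\T_{\bm k^*}$.

\begin{prop}\label{prop:T}
$\T_{\bm k}$ is a closed oriented field with small derivation and coefficient structure $\bm k$.
\end{prop}
\begin{proof}
It is the directed union of the spherically complete d-valued subfields $\E_n(m)$ with $n\ges m$. In $\E_n(m)$ we have $\max\Psi=v\phi_m$, and $\phi_{m+1}\prec\phi_m$. So $\T_{\bm k}$ is ungrounded, and $\upomega$-free by Fact~\ref{fact:omega}(ii).

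By Lemma~\ref{lem:E}(iii), each $s\in\E_n(m)$ with $n\ges m$ equals $(a+\varepsilon)'$ for some $a$ in the $m$th copy of $A_n$ and some $\varepsilon\prec1$ in $\E_n(m)$. Then also $s=(e^a\sum_j\varepsilon^j/j!)^\dagger$. With Fact~\ref{fact:newt}(iv), this shows that $\T_{\bm k}$ is closed.

If $g\succ1$, then $g^\dagger\sim a'=\phi_m\delta a$ for some $m$ and some $a>0$. This gives (O1), and (O2) follows from Lemma~\ref{lem:E}(i) and \eqref{eq:t}. Finally, the elements $\ell_m\coloneqq t_mz_m$ form a logarithmic sequence with $\ell_0'=1$.
\end{proof}

\section{The embedding theorem}\label{sec:embed}

In this section $K$ and $K^*$ are closed oriented fields, $E$ is a substructure of $K$, and $i\colon E\to K^*$ is an embedding.

\subsection{Constants and logarithms}
We use two observations repeatedly. First, a differential subfield of $K$ that is an immediate extension of $E$ is a substructure, and any extension of $i$ to a valued differential field embedding of it respects $\ac$.

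Second, let $(g_j)$ in $K^\x$ and $(g_j^*)$ in $(K^*)^\x$ be families with $\ac(g_j)\in E$ and $\ac(g_j^*)=i\ac(g_j)$. A \deft{term} is a product $u=a\prod_jg_j^{k_j}$ with $a\in E^\x$ and integers $k_j$, almost all but not all zero. Put $u^*\coloneqq i(a)\prod_j(g_j^*)^{k_j}$. Suppose that
\begin{equation}\label{eq:terms}
\text{for every term $u$, the values $vu$ and $vu^*$ are nonzero and have the same sign.}
\end{equation}
Then each nonzero polynomial in the $g_j$ over $E$ has a unique dominant summand, and the corresponding summand dominates on the other side. So $E((g_j)_j)$ is closed under $\ac$, and $g_j\mapsto g_j^*$ extends $i$ to a valued field embedding of it that respects $\ac$.

\begin{lem}\label{lem:const}
Let $D$ be a field with $C_E\subseteq D\subseteq C$, and let $j\colon D\to C^*$ be an embedding of fields with cones that agrees with $i$ on $C_E$. Then $E(D)$ is a substructure with constant field $D$ and value group $\Gamma_E$, and $i\cup j$ extends to an embedding $E(D)\to K^*$. If $E$ is $\upomega$-free, so is $E(D)$.
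\end{lem}
\begin{proof}
Let $d_1,\dots,d_n\in D$ be linearly independent over $C_E$, let $a_1,\dots,a_n\in E$ be not all zero, and let $a$ be one of them of least valuation. Take $c_r\in C_E$ with $a_r/a-c_r\prec1$. Then $d\coloneqq\sum_rc_rd_r\neq0$, so
\[
\sum_rd_ra_r\sim da,\qquad\sum_rj(d_r)i(a_r)\sim j(d)i(a).
\]
Thus $E$ and $D$ are linearly disjoint over $C_E$, and the resulting differential field embedding respects the valuation and $\ac$. The last claim is Fact~\ref{fact:omega}(i).
\end{proof}

\begin{lem}\label{lem:logs}
Let $(y_n)$ and $(y_n^*)$ be logarithmic sequences in $K$ and $K^*$ with $y_0\in E$, $y_0^*=i(y_0)$, and $v(y_0^\dagger)=\max\Psi_E$. Suppose that $\ac(y_n)\in E$ and $\ac(y_n^*)=i\ac(y_n)$ for all $n$. Then $E(y_1,y_2,\dots)$ is an $\upomega$-free substructure with constant field $C_E$, and $y_n\mapsto y_n^*$ extends $i$ to it.
\end{lem}
\begin{proof}
Let $u=a\prod_{n\ges1}y_n^{k_n}$ be a term, and let $m$ be least with $k_m\neq0$. Then $u^\dagger\sim a^\dagger$ if $a\nas1$, and $u^\dagger\sim(y_m^{k_m})^\dagger$ if $a\asymp1$. The same holds for $u^*$, so \eqref{eq:dag} gives \eqref{eq:terms}. Each $E(y_1,\dots,y_n)$ is a differential field with $\max\Psi=v(y_n^\dagger)$, so Fact~\ref{fact:omega}(ii) applies.
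\end{proof}

\begin{lem}\label{lem:small}
Suppose that $E$ is closed, and let $y\in K$ satisfy $1\prec y\prec E^{\succ1}$ and $\ac(y),\ac(y^\dagger)\in E$. Then $E\langle y\rangle$ is a substructure with $\max\Psi_{E\langle y\rangle}=v(y^\dagger)$. If $y^*\in K^*$ satisfies $1\prec y^*\prec i(E^{\succ1})$, $\ac(y^*)=i\ac(y)$, and $\ac(y^{*\dagger})=i\ac(y^\dagger)$, then $y\mapsto y^*$ extends $i$ to $E\langle y\rangle$.
\end{lem}
\begin{proof}
Put $\phi\coloneqq y^\dagger$. For $b\in E^\x$ choose $f_b\nas1$ in $E$ with $f_b'=b$. As $E$ is ungrounded, (D3) gives $\phi\prec f^\dagger$ for all $f\nas1$ in $E$. So Lemma~\ref{lem:slow}(i) yields
\[
b^\dagger-\phi^\dagger=(b/\phi)^\dagger\sim f_b^\dagger\in E,
\]
and likewise for $y^*$. Since $b^\dagger$ ranges over all of $E$, Fact~\ref{fact:newt}(iii) shows that $F\coloneqq E\langle\phi^\dagger\rangle$ is an immediate extension of $E$, and that $\phi^\dagger\mapsto y^{*\dagger\dagger}$ extends $i$ to $F$.

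We have $E\langle y\rangle=F(\phi,y)$. Consider a term $u=a\phi^my^n$ over $F$; we may assume that $a\in E^\x$. If $m\neq0$, take $b\in E^\x$ with $a\asymp b^{-m}$; then $u^\dagger\sim(f_b^{-m})^\dagger$. If $m=0$, then $u^\dagger\sim a^\dagger$ when $a\nas1$, and $u^\dagger\sim(y^n)^\dagger$ when $a\asymp1$. The same holds for $u^*$. This gives \eqref{eq:terms} and $\Psi_{E\langle y\rangle}=\Psi_E\cup\{v\phi\}$.
\end{proof}

\subsection{Towers}
In this subsection $E$ is closed, $C\subseteq E$, and $\Gamma_E^<$ is cofinal in $\Gamma^<$. Then for each $g\nas1$ in $K$ there is $e\nas1$ in $E$ with $e^\dagger\prec g^\dagger$.

Call $g\in K^\x$ \deft{free} if $\ac(g)=1$ and $vg,v(g^\dagger)\notin\Gamma_E$. A \deft{tower} over $E$ is a sequence $(g_n)$ of free elements with $g_n^\dagger=a_ng_{n+1}$ for some $a_n\in E^\x$. Sequences of this kind come from \cite[Section~16.1]{ADH}. A \deft{copy} of the tower is a sequence $(g_n^*)$ in $K^*$ such that for all $n$ and all $a\in E^\x$,
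\[
\ac(g_n^*)=1,\qquad g_n^{*\dagger}=i(a_n)g_{n+1}^*,\qquad g_n\prec a\Rightarrow g_n^*\prec i(a),\qquad g_n\succ a\Rightarrow g_n^*\succ i(a).
\]

\begin{lem}\label{lem:tower}
If $(g_n^*)$ is a copy of the tower $(g_n)$, then $E(g_0,g_1,\dots)$ is an $\upomega$-free substructure, and $g_n\mapsto g_n^*$ extends $i$ to it.
\end{lem}
\begin{proof}
We first show that $g_{n+1}^\dagger\prec g_n^\dagger$; compare \cite{ADHrev}. Take $e\nas1$ in $E$ with $\phi\coloneqq e^\dagger\prec g_n^\dagger$. By Lemma~\ref{lem:slow}(i),
\[
(a_n/\phi)^\dagger+g_{n+1}^\dagger=(g_n^\dagger/\phi)^\dagger\prec g_n^\dagger.
\]
The summands on the left have different valuations, since $g_{n+1}$ is free. The claim follows.

Now let $u=a\prod_ng_n^{k_n}$ be a term and $m$ be least with $k_m\neq0$. If $a^\dagger\succ g_m^\dagger$, then $a\nas1$ and $u^\dagger\sim a^\dagger$. Otherwise $a^\dagger\prec g_m^\dagger$ and $u^\dagger\sim(g_m^{k_m})^\dagger$. The element $g_n^{*\dagger}$ compares with $i(E^\x)$ as $g_n^\dagger$ compares with $E^\x$, so the same reasoning applies to the copy. This gives \eqref{eq:terms}. The field is a differential field, and it is $\upomega$-free by Fact~\ref{fact:omega}(iii).
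\end{proof}

\begin{prop}\label{prop:copy}
If $K^*$ is $|E|^+$-saturated, then every tower over $E$ has a copy.
\end{prop}
\begin{proof}
Let $X$ range over finite subsets of $E^\x$. For $vg\notin\Gamma_E$, say that $h$ is \emph{$X$-close} to $g$ if for each $b\in X$, either $g,h\prec b$ or $g,h\succ b$. An \emph{$X$-approximation} of a free element $g$ is an $h\in E^\x$ such that
\[
\ac(h)=1,\quad\ac(h^\dagger)=\ac(g^\dagger),\quad h\text{ is $X$-close to }g,\quad h^\dagger\text{ is $X$-close to }g^\dagger.
\]
Put $X^+\coloneqq X\cup\{b^\dagger:b\in X,\ b\nas1\}$. By \eqref{eq:dag}, the last two conditions hold as soon as $h$ is $\{1\}$-close to $g$ and $h^\dagger$ is $X^+$-close to $g^\dagger$.

\emph{Claim 1: every free $g$ has an $X$-approximation.} Take $f\in K$ with $f'=g^\dagger$. Then $f\succ1$ and $vf\notin\Gamma_E$. For $b\in X^+$ take $f_b\nas1$ in $E$ with $f_b'=b$. Lemma~\ref{lem:kappa}(ii) gives $u\succ1$ in $E$ that is $\{f_b:b\in X^+\}$-close to $f$ and has $\ac(u^\dagger)=\ac(f^\dagger)$. Multiplying by a constant, we arrange that $\ac(u)=\ac(f)$. Then $\ac(u')=\ac(g^\dagger)$, and $u'$ is $X^+$-close to $g^\dagger$ by \eqref{eq:der}. Take $h\in E$ with $h^\dagger=u'$ and $\ac(h)=1$. It is $\{1\}$-close to $g$ by Lemma~\ref{lem:sign}(i).

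\emph{Claim 2: let $g,\tilde g$ be free with $g^\dagger=a\tilde g$, $a\in E^\x$. For each $X$ there is $\tilde X\supseteq X$ such that if $\tilde h$ is an $\tilde X$-approximation of $\tilde g$, then the $h\in E$ with $h^\dagger=a\tilde h$ and $\ac(h)=1$ is an $X$-approximation of $g$.} Take $f$ with $f'=g^\dagger$, and take $e\nas1$ in $E$ with $\phi\coloneqq e^\dagger\prec f^\dagger,g^\dagger$. Put $d\coloneqq(a/\phi)^\dagger\in E$. By Lemma~\ref{lem:slow}(i),
\[
w\coloneqq(g^\dagger/\phi)^\dagger=d+\tilde g^\dagger\sim f^\dagger\succ\phi.
\]
Let $\tilde X$ contain $X$, the elements $b/a$ for $b\in X^+\cup\{\phi\}$, the element $\phi$, and $d$ if $d\neq0$. Let $\tilde h$ and $h$ be as in the claim. Then $h^\dagger$ is $X^+$-close to $g^\dagger$, $h^\dagger\succ\phi$, and $\ac(h^\dagger)=\ac(a)=\ac(g^\dagger)$.

Put $w_1\coloneqq(h^\dagger/\phi)^\dagger=d+\tilde h^\dagger$. Since $\tilde g^\dagger\not\asymp d$, either $w\sim d\sim w_1$, or $w\sim\tilde g^\dagger$ and $w_1\sim\tilde h^\dagger$. In both cases $w_1\succ\phi$ and $\ac(w_1)=\ac(w)$. By Lemma~\ref{lem:sign}(ii), $h$ is $\{1\}$-close to $g$. This proves Claim~2.

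Now let $(g_n)$ be a tower and fix $N$ and $X$. Apply Claim~2 successively to $(g_n,g_{n+1})$, obtaining $X=X_0\subseteq\dots\subseteq X_N$. Claim~1 gives an $X_N$-approximation $h_N$ of $g_N$. Going back down, we get $X_n$-approximations $h_n$ of $g_n$ with $h_n^\dagger=a_nh_{n+1}$ for $n<N$. Their images under $i$ show that the conditions defining a copy are finitely satisfiable.
\end{proof}

\subsection{The theorem}

\begin{thm}\label{thm:embed}
Suppose that $E$ is $\upomega$-free and $K^*$ is $|K|^+$-saturated. Let $j\colon C\to C^*$ be an embedding of fields with cones that agrees with $i$ on $C_E$. Then $i\cup j$ extends to an embedding $K\to K^*$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:const} we may assume that $C\subseteq E$. By Zorn it suffices, if $E\neq K$, to extend $i$ to a strictly larger $\upomega$-free substructure. We use the first of the following cases that applies. In Cases 1--3 the extension is $\upomega$-free by Fact~\ref{fact:omega}(i).

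\emph{Case 1: $\Gamma_E$ is not divisible.} Take a prime $p$ and $a\in E^\x$ with $va\notin p\Gamma_E$ and $\ac(a)=1$. Take $b\in K$ with $b^\dagger=a^\dagger/p$ and $\ac(b)=1$, so that $b^p=a$. Take $b^*\in K^*$ likewise for $i(a)$. The valuations of $1,b,\dots,b^{p-1}$ are distinct modulo $\Gamma_E$, so $b\mapsto b^*$ extends $i$ to an embedding of $E(b)$.

\emph{Case 2: $E$ is not newtonian.} Embed the newtonization of $E$ into both $K$ and $K^*$.

\emph{Case 3: there is $s\in E\setminus E^\dagger$.} Take $y\in K$ and $y^*\in K^*$ with $y^\dagger=s$, $y^{*\dagger}=i(s)$, and $\ac(y)=\ac(y^*)=1$. The group $E^\dagger\cong E^\x/C^\x$ is divisible, since $E$ is henselian with divisible value group. So for a term $u=ay^n$ we have $u^\dagger\in E\setminus E^\dagger$. By Fact~\ref{fact:newt}(ii), $u^\dagger=f'$ for some $f\succ1$ in $E$, and then $u^{*\dagger}=i(f)'$. Lemma~\ref{lem:sign}(i) gives \eqref{eq:terms}, so $i$ extends to $E(y)$.

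In the remaining cases $E$ is closed.

\emph{Case 4: there is $y_0\in K$ with $1\prec y_0\prec E^{\succ1}$.} Continue it to a logarithmic sequence $(y_n)$. Corollary~\ref{cor:logseq} and saturation give a logarithmic sequence $(y_n^*)$ in $K^*$ with $y_0^*\prec i(E^{\succ1})$, $\ac(y_0^{*\dagger})=i\ac(y_0^\dagger)$, and $\ac(y_n^*)=i\ac(y_n)$ for all $n$. Apply Lemma~\ref{lem:small} and then Lemma~\ref{lem:logs}.

In the remaining cases $\Gamma_E^<$ is cofinal in $\Gamma^<$.

\emph{Case 5: $v(f-E)$ has no maximum for some $f\in K$.} Then $v(f-E)\subseteq\Gamma_E$. Any finitely many of the conditions $v(Y-a)=v(f-a)$, with $a\in E$, are satisfied by an element of $E$ close enough to $f$. By saturation and Fact~\ref{fact:newt}(iii), $i$ extends to $E\langle f\rangle$. This field is $\upomega$-free by Fact~\ref{fact:omega}(iii).

\emph{Case 6: none of the above.} For each $f\in K\setminus E$ there is $b\in E$ with $v(f-b)$ maximal, and $v(f-b)\notin\Gamma_E$ because $C\subseteq E$. Let $g\in K^\x$ with $vg\notin\Gamma_E$. Then $g^\dagger\notin E^\dagger=E$, so $v(g^\dagger-a^\dagger)\notin\Gamma_E$ for some $a\in E^\x$. Hence $gE^\x$ contains a free element. Choose a free $g_0\in gE^\x$, and recursively a free $g_{n+1}\in g_n^\dagger E^\x$. This is a tower, and we apply Proposition~\ref{prop:copy} and Lemma~\ref{lem:tower}.
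\end{proof}

\section{Ax--Kochen/Ershov and relative quantifier elimination}\label{sec:AKE}

\subsection{Equivalence theorem}
Let $\LL_C$ be the language of rings with a predicate $P$ and any further relation symbols, all to be interpreted on the constant field. Let $\LL$ be $\LL_C$ together with inversion (where $0^{-1}=0$), $\der$, $\prece$, and $\ac$. Let $K$ and $K^*$ be closed oriented fields, viewed as $\LL$-structures. As in \cite[Section~5]{PCtame}, we derive our results from one statement about partial maps. A \deft{good map} is an embedding $E\to K^*$ of an $\upomega$-free substructure $E$ of $K$ whose restriction to $C_E$ is a partial $\LL_C$-elementary map from $C$ to $C^*$.

\begin{thm}\label{thm:equiv}
Every good map is a partial elementary map from $K$ to $K^*$.
\end{thm}
\begin{proof}
We may assume that $K$ and $K^*$ are $\lambda^+$-saturated, where $\lambda$ is an infinite cardinal bounding $|\LL|$ and the size of the given map. We show that the good maps of size at most $\lambda$ form a back-and-forth system. Let $i\colon E\to K^*$ be one and let $a\in K$. Take $K_0\prece K$ of size at most $\lambda$ containing $E$ and $a$. By saturation, $i|_{C_E}$ extends to an elementary embedding $j\colon C_{K_0}\to C^*$. Theorem~\ref{thm:embed} extends $i\cup j$ to a good map on $K_0$. The other direction is symmetric.
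\end{proof}

\begin{cor}\label{cor:AKE}
\leavevmode
\begin{enumerate}
\item If $K$ and $K^*$ have small derivation, then $K\equiv K^*$ if and only if $\bm C\equiv\bm C^*$.
\item If $K\subseteq K^*$ and $C\prece C^*$, then $K\prece K^*$.
\item Each subset of $C^n$ definable in $K$ is definable in the $\LL_C$-structure $C$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), $\bm C$ is definable in $K$ without parameters, which gives one direction. Suppose that $\bm C\equiv\bm C^*$. Then $t_n\mapsto t_n^*$ gives a partial elementary map on $D\coloneqq\Q(t_0,t_1,\dots)$. By \eqref{eq:terms}, it extends to $D(\ell_0)$ with $\ell_0\mapsto\ell_0^*$. By Lemma~\ref{lem:logs}, it extends further to a good map on $D(\ell_0,\ell_1,\dots)$.

In (ii) the inclusion is a good map.

For (iii), let $c,c^*$ be tuples of constants in an elementary extension of $K$ with the same $\LL_C$-type over $C$. Lemma~\ref{lem:const} gives a good map $K(c)\to K(c^*)$ over $K$ with $c\mapsto c^*$. So $c$ and $c^*$ have the same type over $K$, and (iii) follows by compactness.
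\end{proof}

\begin{cor}\label{cor:translate}
Suppose that $\LL_C$ has no further symbols. From an $\LL$-sentence $\sigma$ one can compute a sentence $\sigma^\circ$ about coefficient structures such that $K\models\sigma\Leftrightarrow\bm C\models\sigma^\circ$ for all closed oriented $K$ with small derivation.
\end{cor}
\begin{proof}
Such a $\sigma^\circ$ exists by Corollary~\ref{cor:AKE}(i) and compactness. The axioms are recursive, so we find one by searching through proofs.
\end{proof}

\begin{lem}\label{lem:pure}
For $\bm k=(k,P)$, the sets $\OO$ and $P$ are definable without parameters in the differential field $\T_{\bm k}$, by formulas independent of $\bm k$.
\end{lem}
\begin{proof}
We claim that $f\prece1$ if and only if there are $u$ and $w\neq0$ with $w^2=1+u^4$ and $u'=wf'$. Let $U$ be the power series over $\Q$ with $U(0)=0$, $U'(0)=1$, and $(U')^2=1+U^4$. If $f=c+\varepsilon$ with $c\in k$ and $\varepsilon\prec1$, take $u=U(\varepsilon)$ and $w=U'(\varepsilon)$.

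Conversely, let $u,w$ be given. If $u\succ1$, then $f'\asymp(1/u)'$. If $u\prece1$ and $w\asymp1$, then $f'\asymp u'$. If $w\prec1$, then $u\asymp1$ and $w'=2u^3f'$, so $f'\asymp w'$. In each case $f'\asymp h'$ with $h\prece1$, so $f\prece1$.

Finally, a constant $c$ is in $P$ if and only if $g^\dagger=c$ for some $g\succ1$.
\end{proof}

\subsection{Relative quantifier elimination}
The quantifier elimination of \cite[Chapter~16]{ADH} uses extra predicates to deal with substructures that are not $\upomega$-free. We use an extra parameter instead. Call an element $y$ of an elementary extension of $K$ \deft{generic over $K$} if $1\prec y\prec K^{\succ1}$, $\ac(y^\dagger)=1$, and $y$ begins a logarithmic sequence $(y_n)$ with $\ac(y_n)=1$ for all $n$. Such elements exist by Corollary~\ref{cor:logseq}. An $\LL$-formula is \deft{special} if all its quantifiers range over $C$.

\begin{thm}\label{thm:QE}
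For each $\LL$-formula $\varphi(u)$ there is a special formula $\theta(u,z)$ such that $\varphi(a)\leftrightarrow\theta(a,y)$ holds whenever $K$ is a closed oriented field, $a$ is a tuple in $K$, and $y$ is generic over $K$. For $\bm k=(k,P)$ and $a$ in $\T_{\bm k}$, the equivalence $\varphi(a)\leftrightarrow\theta(a,\ell_n)$ holds for all large enough $n$.
\end{thm}
\begin{proof}
The structures $(K_1,K,a,y)$ with $K\prece K_1$, $a$ in $K$, and $y\in K_1$ generic over $K$ form an elementary class. Suppose that in two of them $(a,y)$ and $(a^*,y^*)$ satisfy the same special formulas. By compactness it suffices to show that $\varphi(a)\Leftrightarrow\varphi(a^*)$.

Let $E$ be the substructure generated by $a$ and $y$. Then $(a,y)\mapsto(a^*,y^*)$ gives an embedding of $E$ that is elementary on constants. By Lemma~\ref{lem:small}, $E\subseteq K\langle y\rangle$ and $\max\Psi_E=v(y^\dagger)$. By Lemma~\ref{lem:logs}, the embedding extends to a good map, and Theorem~\ref{thm:equiv} applies.

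The $\ell_n$ are coinitial in $\T_{\bm k}^{\succ1}$ and $\ac(\ell_n)=\ac(\ell_n^\dagger)=1$. So in every nonprincipal ultrapower of $\T_{\bm k}$ over $\N$, the class of $(\ell_n)$ is generic over $\T_{\bm k}$. This gives the last claim.
\end{proof}

\begin{thm}\label{thm:NIP}
If the $\LL_C$-structure $C$ has NIP, then so does $K$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:QE}, it suffices to show that special formulas have NIP. Let $M$ be the valued field $K$, without $\der$ and $C$, with the angular component into its residue field and with the $\LL_C$-structure transported to the residue field. It is henselian of residue characteristic $0$, with NIP residue field and divisible value group. So $M$ has NIP by the theorem of Delon and B\'elair; see \cite[Theorem~7.1]{Ri}.

Call a formula of the pair $(M,C)$ \emph{bounded} if it consists of a formula of $M$ preceded by quantifiers over $C$. Since $\der\ac(f)=0$, the rules of differentiation turn a special formula $\theta(u)$ into one without $\der$, applied to $(u,u',\dots,u^{(r)})$. Each occurrence of $\ac(f)$ can then be replaced by a variable, quantified over $C$, whose residue is the angular component of $f$. The result is equivalent to a bounded formula.

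By \cite[Theorem~2.4]{CS}, all bounded formulas have NIP provided that no formula of the pair, with parameters, alternates infinitely often along an indiscernible sequence of tuples from $C$. This condition follows from Corollary~\ref{cor:AKE}(iii), applied in elementary extensions of $K$, and NIP for $C$.
\end{proof}

Theorem~\ref{thmint:AKE} now follows from Proposition~\ref{prop:T}, Corollaries~\ref{cor:AKE} and~\ref{cor:translate}, Lemma~\ref{lem:pure}, and Theorem~\ref{thm:NIP}.

\section{Universality and decidability}\label{sec:universal}

\subsection{Orienting a differential-valued field}
In a general d-valued field, whether an exponential integral of $cf'$ is large or small depends on the constant $c$ in a way that varies with $vf$. To describe all these choices by a single cone, we enlarge the constant field so that leading coefficients remember valuations. First we show how to adjoin exponential integrals.

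\begin{lem}\label{lem:adjoin}
Let $E$ be an algebraically closed, $\upomega$-free, newtonian oriented field and let $s\in E\setminus E^\dagger$. Then $E$ has an oriented extension $E(y)$ with $y^\dagger=s$ and the same constant field.
\end{lem}
\begin{proof}
Take $y$ transcendental over $E$ with $y'=sy$. For $u\in G\coloneqq E^\x y^{\Z}$ choose $h_u\in E$ with $h_u'=u^\dagger$. The map $u\mapsto h_u+\OO_E$ is a homomorphism $G\to E/\OO_E$. Its kernel is $\OO_E^\x$, because $\der\OO_E\subseteq(1+\oo_E)^\dagger$ and $E^\dagger$ is divisible. Declare $u\succ1$ if $h_u\succ1$ and $\ac(h_u)\in P$. This orders the group $G/\OO_E^\x=\Gamma_E\oplus\Z$, and by (O1) it extends the ordering of $\Gamma_E$. Give each polynomial in $y$ the valuation of its dominant summand, and put $\ac(y)\coloneqq1$. The residue field does not change.

Let $I$ be the set of $f\in E(y)$ with $f\prec h'$ for all $h\in E^{\succ1}$. We claim that $u'\in I$ for $u\prece1$ in $G$. This is clear if $u\asymp1$, so let $u\prec1$ and $h\in E^{\succ1}$. If $h_u'\prece h'$, then $u'=uh_u'\prec h'$. Otherwise $a\coloneqq h'/h_u'\prec1$ lies in $E$, so $a'\prec h'$, that is, $a^\dagger\prec h_u'$. Then $h_a\prec h_u$ and $h_{u/a}\sim h_u$. So $u\prec a$, which again says that $u'\prec h'$.

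Each $f\in E(y)^\x$ equals $u(1+\varepsilon_1)/(1+\varepsilon_2)$, where $u\in G$ and $\varepsilon_1,\varepsilon_2$ are finite sums of elements $\prec1$ of $G$. By the claim, $f^\dagger-u^\dagger\in I$. Hence $f'\in I$ if $f\prece1$, and $f^\dagger\sim h_u'$ if $f\nas1$. This gives (D2). So nonzero constants have valuation $0$, the constant field does not grow, and (D1) holds.

If $u_1,u_2\succ1$ in $G$ and $h_{u_1}\prec h_{u_2}$, then $h_{u_2/u_1}\sim h_{u_2}$, so $u_2\succ u_1$. This gives (D3). Axiom (O1) holds by construction, and (O2) is vacuous.
\end{proof}

\begin{thm}\label{thm:universal}
Every d-valued field $K$ is a valued differential subfield of an algebraically closed, closed oriented field. Given $c\in C^\x\setminus\Q^>$, we can arrange that $p,-cp\in P$ for some constant $p$.
\end{thm}
\begin{proof}
If no $c$ is given, take $c=-1$. By Fact~\ref{fact:omega} we may assume that $K$ is $\upomega$-free and algebraically closed. Since $C^\x$ is divisible, $K$ has an angular component $\ac_0$. Let $p$ be an indeterminate, let $\tau^\Gamma$ be a multiplicative copy of $\Gamma$, and let $k$ be an algebraically closed field containing the group ring $C[p][\tau^\Gamma]$. Define
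\[
\ac(f)\coloneqq\ac_0(f)\,\tau^{vf}\in k^\x\qquad(f\in K^\x).
\]
Let $Q$ be the set of $f\in K$ with $f'\sim g^\dagger$ for some $g\succ1$ in $K$. Let $S$ be the additive semigroup generated by $1$, $p$, $-cp$, and $\ac(Q)$.

We claim that $0\notin S$. The elements $1$, $p$, and $\tau^\gamma$ for $\gamma<0$ are linearly independent over $C$, and $c\notin\Q^>\cup\{0\}$. So if $0\in S$, then there are $f_1\asymp\dots\asymp f_n$ in $Q$ with $\sum_r\ac_0(f_r)=0$, that is, $\sum_rf_r\prec f_1$. Take $g_r\succ1$ with $g_r^\dagger\sim f_r'$. Then $(g_1\cdots g_n)^\dagger\prec g_1^\dagger$, contradicting (D3). By Lemma~\ref{lem:cone}, $S$ is contained in a cone $P$ of $k$.

Each nonzero element of $K(k)$ is $\sim df$ for some $d\in k^\x$ and $f\in K^\x$. Assigning to it $d\ac(f)$ gives a well-defined angular component on $K(k)$, and (O1) holds for $f,g\in K$.

Now we make an observation. Let $F\subseteq F_1$ be d-valued fields with $F$ $\upomega$-free and $\Gamma_{F_1}\subseteq\Q\Gamma_F$, and equip $F_1$ with a cone and an angular component. If (O1) holds for elements of $F$, then it holds in $F_1$. Indeed, let $f'\sim g^\dagger$ with $g\succ1$ in $F_1$. Take $n\ges1$ and $g_0,f_0\in F^{\succ1}$ with $g_0\asymp g^n$ and $f_0'\sim g_0^\dagger$. Then $f_0\sim nf$, so $\ac(f)\in P$.

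Thus $K(k)$ is an $\upomega$-free oriented field. Any $\upomega$-free oriented field with constant field $k$ has an algebraically closed, $\upomega$-free, newtonian oriented extension with constant field $k$. To get it, pass to the algebraic closure, extend $\ac$ using the divisibility of $k^\x$, take the newtonization, and apply the observation. Alternating this step with Lemma~\ref{lem:adjoin} and taking unions of chains gives a closed oriented field.
\end{proof}

\subsection{Consequences}
Here we use the language $\{0,1,+,-,\cdot,\der,\prece\}$ of valued differential fields.

\begin{thm}\label{thm:decide}
It is decidable whether an existential sentence holds in some d-valued field. If it holds in one containing an $x\succ1$ with $x'=1$, then it holds in $\T_{\bm k}$ for some coefficient structure $\bm k$ with underlying field $\CC$.
\end{thm}
\begin{proof}
Let $\sigma$ be existential, and let $\tilde\sigma$ say that $\sigma$ holds for the derivation $\phi\der$, for some $\phi\neq0$. Every d-valued field has a d-valued extension with an element $x\succ1$, and we can divide the derivation by $x'$. So $\sigma$ holds in some d-valued field if and only if $\tilde\sigma$ holds in one with an $x\succ1$ such that $x'=1$. It therefore suffices to consider fields with such an $x$.

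By Theorem~\ref{thm:universal}, Proposition~\ref{prop:T}, and Corollary~\ref{cor:translate}, $\sigma$ holds in such a field if and only if $\sigma^\circ$ holds in some coefficient structure. Since $\bm k\subseteq\bm k^*$ implies $\T_{\bm k}\subseteq\T_{\bm k^*}$, the sentence $\sigma^\circ$ is preserved under extensions of coefficient structures. By the \L o\'s--Tarski theorem it is equivalent in them to an existential sentence, which we find by searching through proofs.

In this sentence, replace the $t_n$ that occur by existentially quantified variables subject to \eqref{eq:t}. Replace $u\notin P$ by $u=0\vee-u\in P$, and introduce variables for inverses and for values of polynomials. We are left with finitely many problems of the following form. Given an ideal $\mathfrak a$ of $\Q[U_1,\dots,U_n]$ containing $U_1-1$, and $1\les m\les n$, is there a zero $u$ of $\mathfrak a$ in a field with a cone containing $u_1,\dots,u_m$?

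We claim that there is if and only if some minimal prime $\mathfrak p$ of $\mathfrak a$ contains no nonzero form $q_1U_1+\dots+q_mU_m$ with all $q_r\in\N$. The prime ideal of a solution contains no such form, and it contains a minimal prime of $\mathfrak a$. Conversely, given $\mathfrak p$, embed $\Q[U]/\mathfrak p$ in $\CC$. The images of $U_1,\dots,U_m$ generate an additive semigroup containing $1$ but not $0$, so Lemma~\ref{lem:cone} gives a suitable cone of $\CC$.

This criterion can be tested. One computes the minimal primes, finds the linear forms in each by Gr\"obner bases and linear algebra, and applies linear programming. The last statement follows too, since the solution above lies in $\CC$ and the remaining $t_n$ can be taken to be $1$.
\end{proof}

\begin{thm}
One formula defines $\Q^>$ in every existentially closed d-valued field. Hence the theory of d-valued fields has no model companion.
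\end{thm}
\begin{proof}
Let $K$ be existentially closed and $c\in C^\x$. We claim that $c\notin\Q^>$ if and only if there are $g,h\in K^\x$ with $g\succ1\succ h$ and $h^\dagger=cg^\dagger$. If $c=m/n$ with $m,n\ges1$, then $h^n/g^m$ would be constant, which is impossible. Otherwise take an extension and $p$ as in Theorem~\ref{thm:universal}. In it choose $f\succ1$ with $\ac(f)=p$, and $g,h$ with $g^\dagger=f'$ and $h^\dagger=cf'$. Then $g\succ1\succ h$ by Lemma~\ref{lem:sign}(i), so such elements exist in $K$.

The theory is inductive, so a model companion would axiomatize its existentially closed models. By compactness, no formula defines a countably infinite set in all models of a consistent theory.
\end{proof}

\section{Tame pairs}\label{sec:pairs}

Let $K$ be a closed oriented field and $L$ a closed substructure. Let $\Delta$ be the convex hull of $\Gamma_L$ in $\Gamma$, and put
\[
\dot\OO\coloneqq\{f\in K:f\prece a\text{ for some }a\in L\},\qquad\dot\oo\coloneqq\{f\in K:f\prec L^\x\}.
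\]
Following \cite{PCtame}, we call $(K,L)$ a \deft{tame pair} if $C\subseteq L\neq K$ and $\dot\OO=L+\dot\oo$. In that case $\Gamma_L=\Delta\neq\Gamma$. We view tame pairs in the language $\LL$ with predicates for $L$ and $\dot\OO$.

\begin{lem}\label{lem:Delta}
For $g\nas1$ we have $vg\in\Delta\Leftrightarrow v(g')\in\Delta\Leftrightarrow v(g^\dagger)\in\Delta$. If $g\succ L$, then $L\prec g^\dagger\prec g$.
\end{lem}
\begin{proof}
The first equivalence follows from \eqref{eq:der} and $\der L=L$, and it shows that $vg\in\Delta$ implies $v(g^\dagger)\in\Delta$. If $vg\notin\Delta$, then $g^\dagger\succ L$ by (D3) and $L^\dagger=L$. If $g\succ L$, then $(1/g)'\prec1$ since $1\in\der L$, so $g^\dagger\prec g$.
\end{proof}

\begin{lem}
Every closed oriented field $K_0$ satisfies $K_0\prece L$ for some tame pair $(K,L)$.
\end{lem}
\begin{proof}
Take $K\succe K_0$ in which the convex hull $\Delta$ of $\Gamma_{K_0}$ is proper. Let $L\supseteq K_0$ be a maximal $\upomega$-free substructure with $\Gamma_L\subseteq\Delta$. Then $C\subseteq L$ by Lemma~\ref{lem:const}. By Lemma~\ref{lem:Delta}, the extensions in Cases 1--5 of the proof of Theorem~\ref{thm:embed} keep the value group inside $\Delta$. So none of these cases applies, and $L$ is closed. If $f\in\dot\OO\setminus(L+\dot\oo)$, then $v(f-b)\in\Delta\setminus\Gamma_L$ for some $b\in L$. The tower built from $f-b$ in Case~6 has all its values in $\Delta$, contradicting maximality. Finally, $K_0\prece L$ by Corollary~\ref{cor:AKE}(ii).
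\end{proof}

For models of the theory of $\T$, without $\ac$, the counterpart of the next theorem is proved in \cite{PCtame} by means of differential-henselianity.

\begin{thm}\label{thm:pairs}
Let $(K,L)$ and $(K^*,L^*)$ be tame pairs.
\begin{enumerate}
\item If $L\equiv L^*$, then $(K,L)\equiv(K^*,L^*)$.
\item If $(K,L)\subseteq(K^*,L^*)$ and $C\prece C^*$, then $(K,L)\prece(K^*,L^*)$.
\item Each subset of $L^n$ definable in $(K,L)$ is definable in $L$.
\end{enumerate}
\end{thm}
\begin{proof}
Consider good maps $i\colon E\to K^*$ that respect $L$ and $\dot\OO$, where $L_E\coloneqq L\cap E$ is closed and $\dot\OO\cap E\subseteq L_E+\dot\oo$. Suppose that both pairs are sufficiently saturated. Let $(K_0,L_0)\prece(K,L)$ be small with $E\subseteq K_0$, and let $j\colon L_0\to L^*$ be any elementary embedding that agrees with $i$ on $L_E$; one exists by Theorem~\ref{thm:equiv}. We show that $i\cup j$ extends to a map of the same kind on $K_0$.

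By back-and-forth, all such $i\cup j$ are then elementary for the pairs. This gives (i) by starting from a small $E\prece L$, and (ii) by starting from the inclusion. It gives (iii) as in Corollary~\ref{cor:AKE}, since $j$ is arbitrary.

Repeat the proof of Lemma~\ref{lem:const} with $\dot\OO$, $L_E$, $L_0$ in place of $\OO$, $C_E$, $D$. It extends $i\cup j$ to a differential field embedding of $E(L_0)$. Each nonzero element of this field lies in $ab(1+\dot\oo)$ for some $a\in E^\x$ and $b\in L_0^\x$, and its image lies in $i(a)j(b)(1+\dot\oo^*)$. So the embedding respects $\prece$, $\ac$, and $\dot\OO$. Its domain is $\upomega$-free by Fact~\ref{fact:omega}(iii). Take a maximal extension, again written $i$, to an $\upomega$-free substructure $F\subseteq K_0$, subject to respecting $\dot\OO$.

Suppose that $F\neq K_0$, and go through the cases of Theorem~\ref{thm:embed}. In Cases 1, 2, and 5 the new value group lies in $\Q\Gamma_F$, so $\dot\OO$ is still respected. In Case~3 it is respected by Lemma~\ref{lem:Delta}, since every term $u$ has $u^\dagger\in F$. Case~4 cannot occur. So we are in Case~6. There, every extension of $i$ respects $\dot\OO$ unless some $g_0\in K_0$ satisfies $L\prec g_0\prec F\setminus\dot\OO$.

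Take such a $g_0$ with $\ac(g_0)=1$, and put $c_n\coloneqq\ac(g_n^\dagger)$ and $g_{n+1}\coloneqq g_n^\dagger/c_n$. By Lemma~\ref{lem:Delta}, $L\prec g_{n+1}\prec g_n$, so $(g_n)$ is a tower over $F$. For any $g$ with $g^\dagger\succ L$, Lemma~\ref{lem:sign}(ii) with $e\in L$ gives
\begin{equation}\label{eq:large}
g\succ1\ \Longleftrightarrow\ \ac(g^\dagger)/\ac(g^{\dagger\dagger})\in P.
\end{equation}
In particular $c_n/c_{n+1}\in P$. Let $N\in\N$ and $b_0\succ L^*$ in $K^*$, and put $b_{n+1}\coloneqq b_n^\dagger$. Lemma~\ref{lem:kappa}(i), for the interval $(vb_N,\chi(vb_N))$, gives $h_N\in K^*$ with
\[
L^*\prec h_N\prec b_N,\qquad\ac(h_N)=1,\qquad\ac(h_N^\dagger)=i(c_N).
\]
For $n<N$ define $h_n$ by $h_n^\dagger=i(c_n)h_{n+1}$ and $\ac(h_n)=1$. Downward induction, using \eqref{eq:large} in $K^*$ and \eqref{eq:dag}, gives $L^*\prec h_n\prec b_n\prece b_0$. By saturation the tower has a copy with $g_n^*\succ L^*$ for all $n$.

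In the proof of Lemma~\ref{lem:tower}, each term satisfies $u^\dagger\sim a^\dagger$ or $u^\dagger\asymp g_m^\dagger$. So by Lemma~\ref{lem:Delta} the resulting extension of $i$ respects $\dot\OO$, contradicting maximality. Thus $F=K_0$. Since $\dot\OO\cap K_0\subseteq L_0+\dot\oo$, the preimage of $L^*$ is $L_0$, so $i$ respects $L$ as well.
\end{proof}

\section{The case of complex transseries}

Let $P=\{c:\operatorname{Re}c>0\}\cup\ii\R^>$ and $\T_{\CC}=\T_{(\CC,P)}$. This is an algebraically closed field containing $\T[\ii]$, and $1\prec e^{\ii x}\prec e^{rx}$ in it for all real $r>0$. By Corollary~\ref{cor:AKE}(i), its theory is that of closed oriented fields with small derivation, with all $t_n=1$, and with $(C,P)\equiv(\CC,P)$.

\begin{thm}\label{thm:complex}
In the language of differential rings with $\ac$, the theory of $\T_{\CC}$ is model complete, decidable, and has NIP. The subsets of $\CC^n$ definable in $\T_{\CC}$ are exactly the semialgebraic subsets of $\R^{2n}$. The theory of tame pairs of its models is complete and decidable.
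\end{thm}
\begin{proof}
The element $\ii$ is the only square root of $-1$ in $P$, and comparing arguments shows that
\[
\R^>=\{c\in\CC^\x:\ii c\in P\text{ and }\ii/c\in P\}.
\]
So $(\CC,P)$ has the same definable sets as the field $\CC$ with a predicate for $\R$. It is therefore decidable and has NIP, and its definable sets are the semialgebraic ones. By the display, an embedding between models of its theory restricts to an embedding of the corresponding real closed fields, and hence is elementary.

In any oriented field, $f\prec1$ if and only if $\ac(1+f)=\ac(1-f)=1$. In $\T_{\CC}$, a constant $c$ is in $P$ if and only if $g^\dagger=c$ for some $g\succ1$, and $\CC^\x\setminus P=-P$. So an embedding between models in the stated language respects $\prece$ and $P$, and it is elementary by Corollary~\ref{cor:AKE}(ii). The remaining claims about $\T_{\CC}$ follow from Theorem~\ref{thmint:AKE}. The theory of tame pairs is complete by Theorem~\ref{thm:pairs}(i) and recursively axiomatized, so it is decidable.
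\end{proof}

\end{document}
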